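\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calU}{{\mathcal U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{N}
\newcommand{\defi}[1]{\textsf{#1}}
\numberwithin{equation}{section}

\title{Integral points on plane curves over function fields and Smale's fifth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite field $\F$. We show that deciding whether a polynomial equation $f(t,x,y)=0$ over $\F$, of arbitrary degree, has a solution $x,y\in\F[t]$ is NP-complete. In particular it can be done in exponential time, which answers the function field analogue of Smale's fifth problem. The proof uses Frobenius descent to show that a solution on a hyperbolic curve either has degree polynomial in $\deg f$ or is obtained from data of polynomial size by a power of Frobenius. The second alternative cannot be dropped: we give equations of positive genus whose least solution has doubly exponential degree.
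\end{abstract}

\maketitle

\section{Introduction}
Let $\F$ be a finite field with $q$ elements and let $R=\F[t]$. In this paper we determine how hard it is to decide whether an equation $f(x,y)=0$ with coefficients in $R$ has a solution in $R$, and how large its least solution can be. No restriction is placed on the degree of $f$ or on the singularities of the curve it defines.

We first recall the situation over $\Z$. The fifth of Smale's problems \cite{Sma98} asks whether the solvability of $f(x,y)=0$ in integers can be decided in time $2^{s^c}$, where $s$ is the size of the list of all coefficients of $f$ and $c$ is a constant. Smale pairs the question with a height bound hypothesis: a solvable equation of positive genus should have a solution whose logarithmic height is polynomial in $s$. For quadratic equations the problem is in NP by a theorem of Lagarias \cite{Lag79}, and it is NP-complete if the unknowns range over the natural numbers \cite{MA78}. We know of no algorithm with the required running time for all $f$.

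Over $R$, solvability is undecidable when the number of unknowns is unrestricted \cite{Den79}; see \cite{Phe91} and \cite{PV26} for $\F(t)$. In two unknowns there are the finiteness theorems of Samuel \cite{Sam66} and Voloch \cite{Vol91a, Vol91b}, explicit bounds for special families of equations \cite{Mas84}, and the height inequalities of Szpiro \cite{Szp81} and Kim \cite{Kim97}. These inequalities are stated for a semistable model, and they either involve the number of times the curve descends under Frobenius or assume that it does not descend. They do not apply to isotrivial curves, where the heights can be unbounded. We are not aware of an earlier bound for the complexity of the general problem.

\subsection{Results for equations in two unknowns over $\F[t]$}
The field $\F$ is fixed, and $f\in\F[t,x,y]$ of total degree at most $d$ is presented by the list of all its coefficients. Our main result, Theorem \ref{thm: NP}, is that deciding whether $f$ has a zero in $R^2$ is NP-complete. It can therefore be done in time $2^{d^c}$, and Smale's question has a positive answer over $R$.

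The main step is Theorem \ref{thm: height}, which describes the solutions when the curve is hyperbolic. If the curve is not isotrivial, every solution has degree at most $d^c$, with $c$ independent of the genus. If it is isotrivial, each remaining solution has the form $x=\sum\lambda_ia_i^{q^n}$, $y=\sum\mu_ia_i^{q^n}$, where everything except $n$ has polynomial size. We show that $n$ can be taken to have polynomially many digits, and that such an expression can be tested without being expanded. This is necessary, because the height bound hypothesis is false over $R$: in Example \ref{ex: large} the least solution has degree at least $\exp\exp(c\sqrt{d\log d})$.

We lift a point to its tangent direction and bound its height with a symmetric differential, as in the work of Grauert \cite{Gra65} and Vojta \cite{Voj91}. The points which escape this bound descend under Frobenius. This alternative goes back to \cite{Sam66} and \cite{Vol91a}, and it is used for constant curves and their symmetric squares in \cite{CV22} and \cite{BV21}. Repeating it naively would enlarge the equation of the curve at every step. The new ingredient is Proposition \ref{prop: coordinates}, which provides coordinates of polynomial size that descend exactly as far as the curve does.

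\section{Notation and Background}
Let $p$ be the characteristic of $\F$, put $K=\F(t)$, and let $d\ge2$. We call a number \defi{small} if it is at most $d^c$ in absolute value, where $c$ depends only on $q$. To say that a construction takes small data to small data means that its output is bounded by a polynomial, depending only on $q$, in a bound for its input. We only ever compose a bounded number of such constructions, although each may be applied to a small number of objects in parallel.

\subsection{Small elements and small curves}\label{subsec: small}
An extension $F/K$ is \defi{small} if it is generated by a root of a separable polynomial in $R[U]$ of small total degree. Its degree and genus are then small. We write $\calO_F$ for the integral closure of $R$ in $F$ and $\partial$ for the derivation $d/dt$ of $F$. Degrees of places $v$ of $F$ are taken over $\F$. The height $h(a)$ of $a\in F$ is the degree of its divisor of poles, and $a$ is small if $h(a)$ is. A polynomial over $F$ in a bounded number of variables is small if its degree and coefficients are. We use the following facts freely.

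\begin{enumerate}
\item If $\Phi$ is a polynomial over $\F$, then $h(\Phi(a_1,\dots,a_n))\le\deg\Phi\cdot\sum h(a_i)$. So resultants of small polynomials are small and, by Cramer's rule, a linear system of small size with small entries has a small basis of solutions.
\item A small number of nonzero linear forms, in a small number of variables and over any extension of $F$, are simultaneously nonzero at some vector $(1,\lambda,\lambda^2,\dots)$. Here $\lambda$ may be taken to be a small element of $R$, or to lie in a finite field with a small number of elements.
\item By Gauss's lemma, a factor of a small polynomial is small once it is scaled to have a coefficient equal to $1$. By this and (2), adjoining to $F$ a separable root of a small polynomial gives a small extension of $K$.
\item Suppose that $G(x,u)=0$ and $G_U(x,u)\ne0$, and let $\partial_x^{(k)}$ be the $k$th Hasse derivative with respect to $x$. By Taylor expansion and induction on $k\ge1$, $G_U(x,u)^{2k-1}\partial_x^{(k)}u$ is a polynomial of degree $2k-1$ over $\Z$ in the partial Hasse derivatives of $G$ at $(x,u)$. In particular $\partial^{(k)}a$ is small if $a\in F$ and $k$ are.
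\end{enumerate}
If $a\in F$ and $p^e$ are small, it follows from (4) that
\begin{equation}\label{eq: pbasis}
a=\sum_{i<p^e}a_i^{p^e}t^i\quad\text{with small }a_i\in F,
\end{equation}
since Taylor's formula gives $a_i^{p^e}=\sum_{i\le k<p^e}\binom ki(-t)^{k-i}\partial^{(k)}a$.

Unless stated otherwise, a curve $C/F$ is regular, projective and geometrically integral. It need not be smooth. We write $L=F(C)$ and $g=\dim H^1(C,\calO_C)$. Divisors of degree at least $2g$ are base point free, and those of degree at least $2g+1$ are very ample.

Fix a nonconstant $x\in L$. A function $u\in L$ is \defi{small} if $G(x,u)=0$ for some nonzero small polynomial $G$. By resultants, the sum and product of two small functions are small, and the notion does not change if $x$ is replaced by a nonconstant small function. The curve is \defi{small} if $L$ is generated over $F(x)$ by a bounded number of small functions.

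\begin{lemma}\label{lem: functions}
Let $C$ be a small curve. Then $g$ is small, and $x$ may be chosen so that $L/F(x)$ is separable and $L=F(x,y)$ with $y$ small. A function is then small if and only if its coordinates in the basis $1,y,y^2,\dots$ are quotients of small polynomials in $x$.
\end{lemma}

\begin{proof}
One of the generators of $L$ has nonzero differential in $\Omega_{L/F}$, and we take it as $x$. By (2), a small linear combination of the others is a primitive element $y$. The genus is at most that of the resulting plane model. If $u$ is small, so are the $uy^i$, and so are their traces to $F(x)$ by (3). Inverting the matrix of the trace form shows that the coordinates of $u$ are small. The converse follows by taking the characteristic polynomial of multiplication by $u$.
\end{proof}

We choose $x$ in this way from now on. By the lemma, polynomials of small degree over $\F$ in a small number of small functions are small, and the $F$-linear relations among a small number of small functions have a small basis. Hasse derivatives of small order of small functions are small by (4). The same trace argument shows that small elements of $F$ have small coordinates over $K$.

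A point $P\in C(\overline F)$ is \defi{small} if $x(P)$ is infinite or is a root of a nonzero small polynomial. The finite values of a small function at a small point are small, and the zeros and poles of a nonzero small function are small points. So in proving that a point is small, we may assume that it is not a zero or pole of any of a small number of given nonzero small functions. We do so without further comment.

\begin{lemma}\label{lem: singular}
Let $Z\subset\A^3_F$ be an integral closed subscheme of dimension one whose coordinate functions satisfy nonzero small polynomial relations with one nonconstant coordinate. Then every point of $Z(F)$ at which $Z$ is not smooth has small coordinates.
\end{lemma}

\begin{proof}
Let $P\in Z(F)$. A coordinate which is algebraic over $F$ then lies in $F$ and can be ignored. Let $u,u'$ be two nonconstant coordinates and let $G$ be their irreducible relation, scaled to have a coefficient $1$. Let $G^\partial$ be obtained by applying $\partial$ to the coefficients. If both partial derivatives of $G$ vanish at $P$, then so does $G^\partial$, as we see by differentiating $G(u(P),u'(P))=0$. Since $G$ is not a $p$th power, one of these three polynomials is nonzero, and it is not divisible by $G$. Taking resultants shows that $P$ has small coordinates.

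Otherwise each of these plane projections is smooth at the image of $P$. Choose a place of $F(Z)$ centered at $P$, and a coordinate $u$ for which $u-u(P)$ has least order there. Then $u-u(P)$ is a local parameter on each projection $(u,u')$, so that $G_{u'}(P)\neq0$. By the Jacobian criterion, $Z$ is smooth at $P$.
\end{proof}

\subsection{Small divisors and local heights}
Let $C$ be a small curve, covered by $U_0=\{x\ne\infty\}$ and $U_1=\{x\ne0\}$. A divisor $E$ is \defi{small} if on each $U_i$ it equals $\min_j\dv(w_{ij})$ for a small number of nonzero small functions $w_{ij}$. We write $H^0(E)\subset L$ for its Riemann--Roch space. The next proof tests integrality by raising to a power of $p$, as in \cite{LP03}.

\begin{lemma}\label{lem: RR}
Let $E$ and $E'$ be small divisors.
\begin{enumerate}
\item[(a)] The space $H^0(E)$ has a basis of small functions.
\item[(b)] The divisors $E\pm E'$, $\min(E,E')$ and $\max(E,E')$ are small, as are small multiples of $E$. If $E\ge0$, then $E_{\mathrm{red}}$ is small.
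\item[(c)] If $C$ is smooth and $Q$ is a small point which is separable over $F$, then $F(Q)$ is small and $Q$ is a small divisor on $C_{F(Q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first observe that if $V,V'\subset L$ have small bases, and $w$ and $p^e$ are small, then
\begin{equation}\label{eq: semilinear}
\{u\in V: wu^{p^e}\in V'\}
\end{equation}
has a small basis. Indeed, the conditions on the coordinates $c_i$ of $u$ have the form $\sum_ia_{li}c_i^{p^e}=0$ with small $a_{li}\in F$, and \eqref{eq: pbasis} turns them into a small linear system.

Let $y_0,y_1\in yF(x)^*$ be small and integral over $F[x]$ and $F[1/x]$ respectively. Put $A_0=F[x,y_0]$ and $A_1=F[1/x,y_1]$, with discriminants $\Delta_0$ and $\Delta_1$, so that $\Delta_i\calO(U_i)\subset A_i\subset\calO(U_i)$. A function $u$ lies in $H^0(E)$ if and only if $uw_{ij}\in\calO(U_i)$ for all $i,j$. In that case the coordinates of $\Delta_0uw_{01}$ in powers of $y_0$ are polynomials in $x$. They are obtained by a small matrix from the coordinates of $\Delta_1uw_{11}$ in powers of $y_1$, which are regular at $x=\infty$, so they have small degree. Hence $H^0(E)$ lies in a space $V$ with a small basis.

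Let $p^e$ be small and larger than the order of every zero of $\Delta_0$ and $\Delta_1$. Then $uw_{ij}\in\calO(U_i)$ if and only if $\Delta_i(uw_{ij})^{p^e}\in A_i$. For $u\in V$, we may replace $A_i$ here by the span of its monomials of small degree. These are conditions of the form \eqref{eq: semilinear}, and imposing them simultaneously proves (a).

In (b), sums, minima and positive multiples are immediate. Let $H$ be a sufficiently large small multiple of the divisor of poles $(x)_\infty$. A small basis $u_j$ of $H^0(E+H)$ has $\min\dv(u_j)=-E-H$, so $-E$ is small. This gives differences and maxima. If $E\ge0$ and $p^e$ exceeds its multiplicities, then
\[H^0(H-E_{\mathrm{red}})=\{u\in H^0(H):u^{p^e}\in H^0(p^eH-E)\}\]
has a small basis, and in the same way $E_{\mathrm{red}}$ is small.

For (c), embed $C$ by a small basis of $H^0(H)$. The affine coordinates of $Q$ are small, and a small combination of them generates $F(Q)$. Over this field $H^0(H-Q)$ is the kernel of a small linear form, and we conclude as before.
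\end{proof}

In what follows, $(c_v)$ denotes a family of nonnegative integers, independent of the point $P$, such that $\sum_vc_v\deg v$ is small. It may change from line to line.

\begin{lemma}\label{lem: local}
Let $u$ and $w_1,\dots,w_n$ be nonzero small functions, with $n$ small and $\dv(u)\ge\min_i\dv(w_i)$. Then for all places $v$, and all $P\in C(F)$ outside a set of small points,
\[v(u(P))\ge\min_iv(w_i(P))-c_v.\]
\end{lemma}

\begin{proof}
By (2) there is a small linear combination $w$ of the $w_i$ with $\min(\dv w_1,\dv w)=\min_i\dv(w_i)$. If $w/w_1$ is constant, then $u/w_1$ is a small constant and we are done. Otherwise $u/w_1$ is integral over $F[w/w_1]$ and $u/w$ is integral over $F[w_1/w]$. The minimal polynomial of $u/w_1$ therefore gives a relation $u^m+\sum_{k\ge1}a_k(w_1,w)u^{m-k}=0$, in which $a_k$ is a small form of degree $k$. Now evaluate at $P$.
\end{proof}

By Lemma \ref{lem: RR}, every small divisor can be written as $E=\min_i\dv(u_i)-\min_j\dv(u'_j)$ with a small number of small functions. We set
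\[\lambda_{E,v}(P)=\min_iv(u_i(P))-\min_jv(u'_j(P)),\qquad h_E(P)=\sum_v\lambda_{E,v}(P)\deg v.\]
Taking products and powers of the functions makes these quantities additive in $E$. Lemma \ref{lem: local} shows that $\lambda_{E,v}\ge\lambda_{E',v}-c_v$ whenever $E\ge E'$. In particular the choices only matter up to $c_v$. If $\deg E>0$, there are a small $n$ and a small $u$ with $nE+\dv(u)\ge(x)_\infty$. The product formula then shows that
\begin{equation}\label{eq: height}
\text{if $\deg E>0$ and $h_E(P)$ is at most a small number, then $P$ is small.}
\end{equation}

\section{Frobenius Descent}
In this section we bound the integral points of a small curve $C$ over a small field $F$. Let $z$ be a nonconstant small function, let $D$ be its reduced divisor of poles, and let $S$ be a set of places of $F$ of small total degree. We call $P\in C(F)$ \defi{integral} if $z(P)$ is an $S$-integer. The pair $(C,D)$ is \defi{hyperbolic} if $2g-2+\deg D>0$, and \defi{smooth} if $C$ is smooth and $D$ is \'etale over $F$.

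\subsection{Tangent directions}
We use differentials over $\F$ rather than over $F$. The space $\Omega_L=\Omega_{L/\F}$ has basis $dt,dx$, and we call an element of $\Sym^m\Omega_L$ small if its coefficients in this basis are. Differentiating the relation between $x$ and $u$ shows that $du$ is small if $u$ is.

For a closed point $Q$ of $C$, the ring $\calO_Q$ is regular and essentially of finite type over the perfect field $\F$, so $\Omega_{\calO_Q/\F}$ is free of rank two. Let $\calE\subset\Omega_L$ be the vector bundle whose stalk at $Q$ is $\Omega_{\calO_Q/\F}$ if $Q\notin D$, and is $\Omega_{\calO_Q/\F}+\calO_Q\,d\pi/\pi$ if $Q\in D$, where $\pi$ is a uniformizer. If $(C,D)$ is smooth, there is an exact sequence
\begin{equation}\label{eq: KS}
0\to\calO_C\,dt\to\calE\to\omega_C(D)\to0.
\end{equation}
A point $P\in C(F)$ outside $D$ gives a map $P^*\colon\calE_P\to\Omega_{F/\F}$, its tangent direction.

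\begin{lemma}\label{lem: generators}
There are a small divisor $H$ and a small number of small forms $\alpha_i$ generating $\calE(3H)$ such that every integral point $P$ is small or satisfies
\[v(P^*\alpha_i)\ge-3\lambda_{H,v}(P)-c_v\qquad\text{for all $i$ and $v$.}\]
\end{lemma}

\begin{proof}
Let $H$ be a small multiple of $(x)_\infty$ with $\deg(H-D)\ge2g+1$. Let $\calU$ consist of small bases of $H^0(H)$ and $H^0(H-D)$, together with their multiples by $t$. We take the forms
\[\alpha=w(u'\,du-u\,du')=wuu'\,d\log(u/u'),\qquad u,u'\in\calU,\]
where either $w\in\calU$, or $u\in H^0(H-D)$ and $w$ belongs to a small basis of $H^0(H+D)$. Since $H$ is very ample, the forms of the first kind generate $\Omega_{C/\F}(3H)$; note that $u=tu'$ gives $wu'^2dt$. Those of the second kind lie in $\calE(3H)$ and supply $d\pi/\pi$ at each point of $D$.

In both cases $wuu'\in H^0(3H)$. A logarithmic differential on $F$ has at most simple poles, so the second expression for $\alpha$ gives the inequality for $v\in S$. For $v\notin S$ we have $\lambda_{D,v}(P)\le c_v$, because $D\le(z)_\infty$. Hence $w(P)$, $u(P)$ and $u'(P)$ all have valuation at least $-\lambda_{H,v}(P)-c_v$. The inequality follows, since $v(b\,da-a\,db)\ge2\min(v(a),v(b))$ for $a,b\in F$.
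\end{proof}

\begin{lemma}\label{lem: vanish}
Let $m$ be a small positive integer and $E$ a small divisor. Then the space of global sections of $(\Sym^m\calE)(-E)$ has a small basis. If $\eta$ is a small section and $\deg E>0$, then every integral point $P$ is small or satisfies $P^*\eta=0$.
\end{lemma}

\begin{proof}
Write $\alpha_i\wedge\alpha_j=\Delta_{ij}\,dt\wedge dx$, consider only the pairs with $\Delta_{ij}\ne0$, and put $W=\min\dv(\Delta_{ij})$. For $\eta\in\Sym^m\Omega_L$, define $b_{ijk}\in L$ by
\begin{equation}\label{eq: cramer}
\Delta_{ij}^m\,\eta=\sum_{k=0}^mb_{ijk}\,\alpha_i^k\alpha_j^{m-k}.
\end{equation}
At each closed point, a pair for which $\Delta_{ij}$ has least order is a basis of $\calE(3H)$. By Cramer's rule, $\eta$ is therefore a section of $(\Sym^m\calE)(-E)$ if and only if every $b_{ijk}$ lies in $H^0(-mW-3mH-E)$. The $b_{ijk}$ for one pair determine $\eta$, and determine the others by small linear formulas. So the first claim follows from Lemma \ref{lem: RR}.

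Given $P$ and $v$, choose the pair minimizing $v(\Delta_{ij}(P))$, so that this valuation is $\lambda_{W,v}(P)$. We have $v(b_{ijk}(P))\ge(m\lambda_{W,v}+3m\lambda_{H,v}+\lambda_{E,v})(P)-c_v$. Together with \eqref{eq: cramer} and Lemma \ref{lem: generators}, this gives $v(P^*\eta)\ge\lambda_{E,v}(P)-c_v$. If $P^*\eta\ne0$, its divisor has small degree. Summing over $v$ and using \eqref{eq: height} finishes the proof.
\end{proof}

Let $\delta$ be a derivation of $L$ extending $\partial$, which we also view as a linear form on $\Omega_L$. We say that $P\in C(F)$ is \defi{tangent} to $\delta$ if $\partial(x(P))=(\delta x)(P)$.

\begin{lemma}\label{lem: pole}
Suppose that $\delta x$ is small and that $\delta(\calE)\not\subset\calO_C$. Then every integral point tangent to $\delta$ is small.
\end{lemma}

\begin{proof}
Put $b_i=\delta(\alpha_i)$. Then $\delta(\calE)=\calO_C(E)$, where $E=-3H-\min\dv(b_i)$ is small. Since $\delta(dt)=1$, the divisor $E$ is effective, and it is nonzero by hypothesis. If $P$ is tangent to $\delta$, then $P^*\alpha_i=b_i(P)\,dt$, and Lemma \ref{lem: generators} gives $\lambda_{E,v}(P)\le v(dt)+c_v$. Now apply \eqref{eq: height}.
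\end{proof}

\subsection{One step of Frobenius descent}
We say that an object over $F$ \defi{descends} to a subfield if it is the base change of an object over that subfield.

\begin{prop}\label{prop: step}
Let $P$ be an integral point.
\begin{enumerate}
\item[(a)] If $(C,D)$ is not smooth, then $P$ is small.
\item[(b)] If $(C,D)$ is smooth and hyperbolic, then $P$ is small or $(C,D,P)$ descends to $F^p$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We claim that the section $dt$ of $\calE$ has a zero. If it does not vanish at $Q\notin D$, then $\Omega_{\calO_Q/F}$ is free of rank one, and $C$ is smooth at $Q$. At $Q\in D$, with residue field $\kappa$, the map $\Omega_{\calO_Q/\F}\to\calE\otimes\kappa$ kills $d\pi$ and so factors through $\Omega_{\kappa/\F}$. If $dt$ does not vanish at $Q$, it is therefore nonzero in $\Omega_{\kappa/\F}$. Then $\kappa/F$ is separable, and the regular curve $C$ is smooth at $Q$. This proves the claim.

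With $W$ as in the proof of Lemma \ref{lem: vanish}, the divisor of zeros of $dt$ is
\[E=\min_i\dv\Bigl(\frac{dt\wedge\alpha_i}{dt\wedge dx}\Bigr)-W-3H,\]
which is small. As $P^*dt\ne0$, Lemma \ref{lem: vanish} shows that $P$ is small.

(b) By \eqref{eq: KS} we have $\deg\calE>0$. The bundle $(\Sym^m\calE)(-(x)_\infty)$ has Euler characteristic $(m+1)(\tfrac m2\deg\calE-\deg(x)_\infty+1-g)$, which is positive for some small $m$. Let $\eta=\sum a_k\,dx^kdt^{m-k}$ be a nonzero small section, and put $\Phi(X)=\sum a_kX^k$. By Lemma \ref{lem: vanish}, we may assume that $\partial(x(P))$ is a root of the reduction of $\Phi$ at $P$, and that the leading coefficient of $\Phi$ is a unit in $\calO_P$. Then $\partial(x(P))$ is a root of the reduction of a monic irreducible factor of $\Phi$. Let $\xi$ be a root of this factor and put $M=L(\xi)$.

Taking the norm of $\Phi$ to $F(x)[X]$ gives a small relation between $x$ and $\xi$. By Lemma \ref{lem: singular}, we may assume that $(x(P),y(P),\partial(x(P)))$ is a smooth point of $\Spec F[x,y,\xi]$. Then $M$ is the function field of a small curve $Z$, and $P$ lifts to an integral point $P'\in Z(F)$ with $\xi(P')=\partial(x(P'))$.

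Suppose first that $M/L$ is inseparable. Then $dx=0$ in $\Omega_{M/F}$, so $L$ is contained in the kernel $M^p(t)$ of $d\colon M\to\Omega_{M/F}$. Writing $x=\sum b_i^pt^i$, we get $dx=a\,dt$ in $\Omega_{M/\F}$, where $a\in M^p(t)$ is a small function. Since $M\ne M^p(t)$, we have $\xi\notin M^p(t)$, so $\xi\ne a$. But $a(P')=\partial(x(P'))=\xi(P')$. Thus $P'$ is a zero of a nonzero small function, and is small.

Suppose now that $M/L$ is separable. Let $\delta$ be the derivation of $M$ extending $\partial$ with $\delta x=\xi$. The point $P'$ is tangent to $\delta$. By Lemma \ref{lem: pole} applied to $Z$, we may assume that $\delta$ takes regular values on the bundle $\calE$ of $Z$, and hence on the pullback of the bundle $\calE$ of $C$. Let $\sigma,\sigma'$ be two $L$-embeddings of $M$ in a Galois closure $\widetilde M$. The linear form $\sigma\delta-\sigma'\delta$ on $\Omega_L$ kills $dt$. By \eqref{eq: KS}, it defines a section of the pullback of $\omega_C(D)^{-1}$ to the normalization of $C$ in $\widetilde M$. This bundle has negative degree, so $\sigma\xi=\sigma'\xi$. Hence $M=L$.

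We have found a derivation $\delta$ extending $\partial$ which preserves $\calO_C$ and the ideal of $D$. The derivation $\delta^p$ preserves them too and is $F$-linear, so it is a section of $\omega_C(D)^{-1}$ and vanishes. We may assume that $x-x(P)$ is a uniformizer at $P$. Tangency then gives $(\delta u)(P)=\partial(u(P))$ for all $u\in\calO_P$, so $\delta$ also preserves the ideal of $P$. By Cartier's theorem \cite[Theorem 5.1]{Kat70}, an $F$-vector space with a connection $\delta$ over $\partial$ satisfying $\delta^p=0$ equals $F\otimes_{F^p}\ker\delta$. Applying this to the sections of $\calO_C$ and of the two ideals on affine open sets shows that $(C,D,P)$ descends to $F^p$.
\end{proof}

\subsection{Coordinates that descend}
In order to carry out all the steps of the descent at once, we need small functions which are intrinsic to $(C,D)$. We build them from the generalized Wronskians of \cite{SV86}.

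\begin{prop}\label{prop: coordinates}
Let $(C,D)$ be smooth and hyperbolic, and let $n\ge2g+1$ be small and prime to $p$. After replacing $F$ by a small extension, there is a small basis $e_0,\dots,e_r$ of $V=H^0(nD)$ with the following property. For every $j\ge0$ and every model $(C^\circ,D^\circ)$ of $(C,D)$ over $F^{p^j}$, the $e_i$ are functions on $C^\circ$. The property persists under further finite separable extensions of $F$.
\end{prop}

\begin{proof}
By Lemma \ref{lem: RR}(c) we may assume that $D$ contains a rational point $Q_0$ which is a small divisor. Let $m\le g+1$ be least with $\dim H^0(mQ_0)=2$, and let $1,s$ be a small basis of this space. The function $s$ is unique up to $s\mapsto as+b$. It is separating, since otherwise it would be a $p$th power over $\overline F$, contrary to the minimality of $m$.

Let $\Lambda$ be a copy of $L$. The curve $C_\Lambda$ has a tautological $\Lambda$-point $\rho$, with local parameter $\zeta=s-s(\rho)$, and the expansion of $u\in L$ at $\rho$ is $\sum_k(\partial_s^{(k)}u)\zeta^k$. In this way we regard $V_\Lambda=V\otimes_F\Lambda$ as a subspace of $\Lambda[[\zeta]]$. Let $\epsilon_0<\dots<\epsilon_r\le n\deg D$ be the orders of its nonzero elements, and let
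\[\psi_i=\sum_{k\ge\epsilon_i}c_{ki}\zeta^k\qquad(0\le i\le r)\]
be its reduced echelon basis. For small $k$, the $c_{ki}\in L$ are small functions by Cramer's rule. Replacing $s$ by $as+b$ multiplies $c_{ki}$ by $a^{\epsilon_i-k}$, and we call $k-\epsilon_i$ the weight of $c_{ki}$.

Put $N=(n+1)\deg D+2g+2m$. We claim that no nonzero operator $\vartheta=(a+b\zeta)\,d/d\zeta$ with $a,b\in\Lambda$ maps $V_\Lambda$ into $V_\Lambda+\zeta^N\Lambda[[\zeta]]$. Indeed, $\vartheta$ is a rational vector field on $C_\Lambda$. For $u,u'\in V_\Lambda$, the function $\vartheta u-u'$ has fewer than $N$ poles, because $ds$ has at most $2g-1+m$ zeros. So we would have $\vartheta V_\Lambda\subset V_\Lambda$. Since $nD$ is very ample, the quotient rule shows that $\vartheta$ is regular. It vanishes on $D$, since otherwise it would take a pole of order $n$ to one of order $n+1$. This contradicts hyperbolicity and proves the claim.

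Consider the nonzero $c_{ki}$ with $k<N$. If all their weights were divisible by $p$, we would have $\zeta\,d\psi_i/d\zeta\equiv\epsilon_i\psi_i$ modulo $\zeta^N$, contrary to the claim. So one of them, say $c$, has weight $\mu$ prime to $p$. For each of them, form the small function
\[w_{ki}=c_{ki}^{\,\mu}/c^{\,k-\epsilon_i},\]
which does not depend on the choice of $s$.

We show that some $w_{ki}$ is separating. Let a prime denote $d/ds$, acting on $\Lambda[[\zeta]]$ through the coefficients. The operator $\psi\mapsto\psi'-d\psi/d\zeta$ kills the expansion of every $u\in L$, so it preserves $V_\Lambda$. If all the $w_{ki}'$ were zero, then with $\beta=c'/(\mu c)$ we would have $c_{ki}'=(k-\epsilon_i)\beta c_{ki}$ for $k<N$. This would give
\[(1-\beta\zeta)\frac{d\psi_i}{d\zeta}\equiv-\Bigl(\psi_i'-\frac{d\psi_i}{d\zeta}\Bigr)-\beta\epsilon_i\psi_i\pmod{\zeta^N},\]
again contrary to the claim. Fix a separating $w=w_{ki}$.

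The function $w$ has a small number of branch values. Choose $\gamma$, in a finite field of small degree, which is neither a branch value nor a value of $w$ on $D$, and choose a point $Q_1$ with $w(Q_1)=\gamma$. It is small and separable, so we may assume that $\gamma$ and $Q_1$ are rational over $F$. Let $e_0,\dots,e_r$ be the reduced echelon basis of $V$ for the expansions at $Q_1$ in powers of $w-\gamma$. The coefficients of these expansions are the values $(\partial_w^{(k)}u)(Q_1)$, so this basis is small.

Finally, let $(C^\circ,D^\circ)$ be a model over $F^\circ=F^{p^j}$, where $F$ may have been enlarged separably. Since $D^\circ$ is \'etale and $F/F^\circ$ is purely inseparable, $Q_0$ is rational over $F^\circ$. So $s$ and a basis of $V$ can be chosen on $C^\circ$, and therefore $w$ is a function on $C^\circ$. We have $\gamma\in F^\circ$, and the fiber $w^{-1}(\gamma)$ is \'etale, so $Q_1$ is rational over $F^\circ$ as well. By uniqueness of the reduced echelon basis, the $e_i$ are functions on $C^\circ$.
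\end{proof}

We now return to a polynomial $f\in\F[t,x,y]$ of degree at most $d$. If $f$ is absolutely irreducible over $K$, we let $C/K$ be the regular projective model of $f=0$, and we let $D$ be the reduced divisor of points at which $x$ or $y$ has a pole. Then $C$ is small, and $D$ is the reduced divisor of poles of $x+\lambda y$ for a small $\lambda\in R$.

\begin{theorem}\label{thm: height}
Suppose that $f$ is absolutely irreducible over $K$, and that $(C,D)$ is hyperbolic or is not smooth. Then there are a small extension $F/K$, a small integer $r$, and small $\lambda_0,\mu_0,\dots,\lambda_r,\mu_r\in F$ such that every zero of $f$ in $R^2$ either has small degree or is of the form
\begin{equation}\label{eq: frob}
x=\sum_{i=0}^r\lambda_ia_i^{q^n},\qquad y=\sum_{i=0}^r\mu_ia_i^{q^n},
\end{equation}
with $n\ge0$ and small $a_i\in\calO_F$. Unless $C$ is smooth and isotrivial, every zero has small degree.
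\end{theorem}

\begin{proof}
By Lemma \ref{lem: singular} we need only consider the zeros which come from points $P\in C(K)$, and by Proposition \ref{prop: step}(a) we may assume that $(C,D)$ is smooth. Apply Proposition \ref{prop: coordinates} to a multiple $mD$ with $x,y\in H^0(mD)$. Then $x=\sum\lambda_ie_i$ and $y=\sum\mu_ie_i$ with small $\lambda_i,\mu_i\in F$. As $\dv(e_i)\ge\min(0,\dv x^m,\dv y^m)$, Lemma \ref{lem: local} gives
\begin{equation}\label{eq: denominators}
v(e_i(P))\ge-c_v\qquad\text{at every finite place $v$.}
\end{equation}
(If $x$ or $y$ is identically zero, it is omitted from the minimum.) Let $S$ consist of the infinite places and those with $c_v>0$.

After a small extension of constants, \S\ref{subsec: small}(2) provides linear combinations $z,z'$ of the $e_i$, with coefficients in the constant field of $F$, such that $(z)_\infty=mD$ and $F(C)=F(z,z')$. Here we use that $z$ is separating, since $p\nmid m$. The point $P$ is integral with respect to $z$ and $S$. Consider the irreducible relations between $z$ and each of $z',e_0,\dots,e_r$, scaled to have a coefficient $1$. They are small.

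If $(C,D,P)_F$ descends to $F^{p^j}$ for every $j$, then the $e_i(P)$ are constants and $P$ is small. Otherwise let $j$ be the largest integer for which it descends. By Proposition \ref{prop: coordinates}, the functions $z,z',e_i$ are defined on the model over $F^{p^j}$, so the coefficients of their relations lie in $F^{p^j}$. Transport this model to $F$ by the isomorphism $a\mapsto a^{1/p^j}$. The relations keep their degrees, and the heights of their coefficients are divided by $p^j$. We obtain a small curve with small functions $e_i$ and an integral point, with bounds that do not depend on $j$. By the maximality of $j$ and Proposition \ref{prop: step}(b), this point is small. Hence
\[e_i(P)=a_i^{p^j}\quad\text{with small }a_i\in F.\]

If $p^j$ is at most a small number, then $P$ is small. This is so if some coefficient of the relation between $z$ and $z'$ is nonconstant, since its height is divisible by $p^j$. In particular it is so if $C$ is not isotrivial. In the remaining case we may assume that $p^j>c_v$ for all $v$, and then $a_i\in\calO_F$ by \eqref{eq: denominators}. Writing $p^j=p^kq^n$ with $p^k<q$ and replacing $a_i$ by $a_i^{p^k}$ gives \eqref{eq: frob}.
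\end{proof}

\section{Deciding Solvability}
We now show that a solvable equation has a \defi{certificate}: a string of small length, checkable in time polynomial in $d$, whose validity implies that $f$ has a zero in $R^2$. A zero of small degree is a certificate. We need two further kinds, one for the zeros \eqref{eq: frob} and one for conics.

\subsection{Large powers of Frobenius}
By an \defi{order} we mean a commutative $R$-algebra $A$ with nonzero discriminant and a finite basis beginning with $1$, given by its multiplication table. If $F$ is small, then $\calO_F$ is an order with a small table. Indeed, it lies between $R[\theta]$ and $\operatorname{disc}(\theta)^{-1}R[\theta]$ for a small integral primitive element $\theta$, and we may take a basis in Hermite normal form.

For an order $A$, the ring $B=A\otimes_\F A$ is free over $R\otimes_\F R=\F[t,T]$. Define
\[\phi_n\colon B\to A,\qquad a\otimes b\mapsto ab^{q^n}.\]
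For nonzero $m\in R$, the $q$th power map is an $\F$-linear endomorphism of $A/mA$, and $\phi_n$ modulo $m$ depends only on its $n$th iterate. By repeated squaring of its matrix, $\phi_n(X)$ modulo $m$ can be computed in time polynomial in $\log n$ and the sizes of $A$, $X$ and $m$. The next lemma reduces exact vanishing to such a computation.

\begin{lemma}\label{lem: zero}
Given $A$ and $X\in B$, one can compute in polynomial time an element $X'\in B$, a nonzero $m\in R$ and an integer $N$, bounded by a polynomial in the size of the input, such that for $q^n>N$,
\[\phi_n(X)=0\iff\phi_n(X')\in mA.\]
\end{lemma}

\begin{proof}
Let $\Delta\in R$ be the discriminant of $A$, and put $\Delta_2=\Delta(t)\Delta(T)$. Write the characteristic polynomial of $X$ over $\F[t,T]$ as $U^k\chi(U)$ with $c=\chi(0)\ne0$, and let $N$ be the total degree of $c$. The algebra $B\otimes\F(t,T)$ is a product of fields. The element $\varepsilon=1-\chi(X)/c$ equals $0$ in the factors where $X=0$ and equals $1$ in the others. Since $B[1/\Delta_2]$ is \'etale over a regular ring, it is normal and contains $\varepsilon$. The denominators of the coordinates of $\varepsilon$ divide $c$, so $X'=\Delta_2^N\varepsilon$ lies in $B$.

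We have $X=X\varepsilon$ and $c\varepsilon\in XB$. For $q^n>N$ we also have $\phi_n(c)=c(t,t^{q^n})\neq0$. So $\phi_n(X)=0$ if and only if the idempotent $\phi_n(\varepsilon)\in A[1/\Delta]$ is zero. This idempotent cuts out a projective $R[1/\Delta]$-module. It is therefore zero if and only if it is zero modulo $m=1+t\Delta$, which is nonconstant and prime to $\Delta$.
\end{proof}

\begin{prop}\label{prop: frobcert}
If $f$ has a zero in $R^2$ of the form \eqref{eq: frob}, then it has a certificate.
\end{prop}

\begin{proof}
Put $A=\calO_F$. The zero is $(\phi_n(X)/b,\phi_n(Y)/b)$, for small $X,Y\in B$ and a small nonzero $b\in R$. Let $\iota_1,\iota_2$ be the two maps from $A$ to the order $A\otimes_RA$. They agree exactly on $R$. So for any data $A,X,Y,b,n$, the pair $(\phi_n(X)/b,\phi_n(Y)/b)$ is a zero of $f$ in $R^2$ if and only if
\begin{enumerate}
\item[(i)] $\phi_n(X)$ and $\phi_n(Y)$ lie in $bA$;
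\item[(ii)] $\phi_n$ kills the images of $X$ and $Y$ under $\iota_1\otimes\iota_1-\iota_2\otimes\iota_2$;
\item[(iii)] $\phi_n$ kills $b^df(t,X/b,Y/b)\in B$.
\end{enumerate}
By Lemma \ref{lem: zero}, once $q^n$ exceeds a small number $N$, these are congruences modulo small polynomials. They can be checked in time polynomial in $d$ and $\log n$.

If $q^n\le N$, our zero has small degree. Otherwise, conditions (i)--(iii) depend only on the $n$th power of one endomorphism of an $\F$-vector space of small dimension $k$. There are only $q^{k^2}$ such endomorphisms. So every power which occurs with $q^n>N$ already occurs with $q^n>N$ and $n\le N+1+q^{k^2}$. We may thus assume that $n$ has a small number of binary digits, and $(A,X,Y,b,n)$ is the certificate.
\end{proof}

\subsection{Conics}
The pairs $(C,D)$ not covered by Theorem \ref{thm: height} are smooth, with $g=0$ and $\deg D\le2$. They include Pell equations, for which we use compact representations in the manner of \cite{Lag79} and \cite{Sch96}.

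\begin{prop}\label{prop: conic}
Suppose that $f$ is absolutely irreducible over $K$ and that $(C,D)$ is smooth and not hyperbolic. If some $P\in C(K)$ gives a zero of $f$ in $R^2$, then $f$ has a certificate.
\end{prop}

\begin{proof}
We may assume that $P$ is not small. As in \eqref{eq: denominators}, a small function $w$ with poles only on $D$ satisfies $v(w(P))\ge-c_v$ at the finite places. After multiplying $w$ by a small element of $R$, we can therefore assume that $w(P)$ is integral over $R$.

If $\deg D=1$, let $1,w$ be a small basis of $H^0(D)$ with $w(P)\in R$. Then $x=X(w)/b$ and $y=Y(w)/b$ for small polynomials $X,Y$ over $R$ and a small nonzero $b\in R$. Replacing $w(P)$ by its remainder modulo $b$ gives a zero of small degree.

If $\deg D=2$, let $F$ be the splitting field of $D$. Let $w$ be a small function on $C_F$ whose divisor is the difference of the two points of $D$, and such that $u=w(P)\in\calO_F$. Applying the above to $1/w$ shows that $0\le v(u)\le c_v$ at the finite places. If $F$ had only one infinite place, $u$ would be small. So $F/K$ is quadratic, with two infinite places $\infty_1,\infty_2$ of degree one.

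Write $\calO_F=R[\theta]$ with $\theta$ small, and $w=U_1+U_2\theta$ with $U_1,U_2\in K(C)$. The norm of $w$ is a small constant $\nu\in R$, and the coordinate ring of $C\setminus D$ is $K[U_1,U_2]/(\Nm(U_1+U_2\theta)-\nu)$. Hence $x=X(U_1,U_2)/b$ and $y=Y(U_1,U_2)/b$, with small polynomials $X,Y$ over $R$ and a small nonzero $b\in R$. Every element of $\calO_F$ of norm $\nu$ which is congruent to $u$ modulo $b$ gives a zero of $f$.

Let $g_F$ be the genus of $F$. The class number of $F$ is at most $(\sqrt q+1)^{2g_F}$, and $\#(\calO_F/b)^*\le q^{2\deg b}$. So there are a small $l\ge1$ and a unit of norm $1$, congruent to $1$ modulo $b$, with divisor $k(\infty_1-\infty_2)$ where $0<k\le2^l$. Multiplying $u$ by a power of this unit, we can assume that $n=v_{\infty_1}(u)$ satisfies $0\le n<2^l$. Put $u_0=u$ and $u_l=1$. For $0<i<l$, use the Riemann--Roch theorem to choose a nonzero $u_i\in\calO_F$ with
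\[\dv(u_i)\ge\lfloor n/2^i\rfloor(\infty_1-\infty_2)-g_F\infty_2.\]
For every $i$, the divisor of $u_i$ differs from $\lfloor n/2^i\rfloor(\infty_1-\infty_2)$ by a divisor whose positive and negative parts have small degree. Thus $\nu_i=\Nm(u_i)$ and $u_i/u_{i+1}^2$ are small. Write $u_i=\beta_iu_{i+1}^2/b_i$ with small $\beta_i\in\calO_F$ and $b_i\in R$.

The certificate consists of $R[\theta]$, $X$, $Y$, $b$ and the $\beta_i,b_i,\nu_i$. The verifier defines the $u_i$ by this recursion, starting from $u_l=1$, but does not compute them. It checks that $\nu_l=1$ and $b_i^2\nu_i=\Nm(\beta_i)\nu_{i+1}^2$, which shows that $\Nm(u_0)=\nu_0$. From $u_{i+1}$ modulo $bb_0\cdots b_i$, it checks that $u_i\in R[\theta]$ and finds $u_i$ modulo $bb_0\cdots b_{i-1}$. Finally it checks that $X$ and $Y$ vanish modulo $b$ at the coordinates of $u_0$, and that $\Nm(U_1+U_2\theta)-\nu_0$ divides $f(t,X/b,Y/b)$ in $K[U_1,U_2]$.
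\end{proof}

\subsection{NP-completeness}
For the lower bound we use an equation whose solutions are Frobenius orbits, a device due to Denef \cite{Den79}. We encode a Boolean formula in the exponent of Frobenius, using congruences as Stockmeyer and Meyer do in \cite{SM73}.

\begin{lemma}\label{lem: orbit}
Let $r=q^2-1$, let $\Pi\in R$ be nonzero, and let $G\in R[x]$. Given $x\in R$, the equation
\begin{equation}\label{eq: hard}
(t^2-t)\bigl(\Pi y-G(x)\bigr)^r=\Pi^r(x^2-x)
\end{equation}
has a solution $y\in R$ if and only if $\Pi$ divides $G(x)$ and $x$ is one of $0$, $1$, $t^{q^{2n}}$ or $1-t^{q^{2n}}$, with $n\ge0$.
\end{lemma}

\begin{proof}
With $y_1=y-G(x)/\Pi$, the equation reads $x^2-x=(t^2-t)y_1^r$. Since $t^2-t$ is squarefree, this forces $y_1\in R$. So it suffices to show that the last equation is solvable in $R$ exactly for the listed $x$. Each of them gives a solution, since $r$ divides $q^{2n}-1$, and the only possible constants are $0$ and $1$.

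Suppose that $x=z^{p^j}$ gives a solution, where $z\in R$ has degree $m$ and $\partial z\ne0$. Then $z^2-z$ vanishes at $0$ and $1$, and its other roots have multiplicity divisible by $r$. So it has at most $2+(2m-2)/r$ distinct roots. It also has at least $2m-\deg\partial z\ge m+1$ distinct roots. As $r\ge3$, we get $m=1$, so $z$ is $t$ or $1-t$. Comparing orders at $0$ gives $p^j\equiv1\pmod r$, so $p^j$ is a power of $q^2$.
\end{proof}

\begin{theorem}\label{thm: NP}
Fix a finite field $\F$ with $q$ elements. The problem of deciding whether $f\in\F[t,x,y]$, given by the list of its coefficients up to total degree $d\ge2$, has a zero in $\F[t]^2$ is NP-complete. It remains NP-hard for polynomials of degree at most $7(q^2-1)$ in $x$ and $y$. There is a constant $c$, depending only on $q$, such that the problem can be decided in time $2^{d^c}$, and such that a solvable equation has a solution of degree at most $\exp\exp(d^c)$.
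\end{theorem}

\begin{proof}
Suppose that $f\neq0$ has a zero in $R^2$. The certificates we have described for a factor of $f$ are also certificates for $f$, so we may assume that $f$ is irreducible. By Lemma \ref{lem: singular}, the zero has small degree or is a smooth point of the plane curve. In the second case $f$ is absolutely irreducible over $K$, and the zero comes from $C(K)$. Theorem \ref{thm: height} with Proposition \ref{prop: frobcert}, or else Proposition \ref{prop: conic}, then provides a certificate. So the problem is in NP, and trying all certificates takes time $2^{d^c}$. The zero described by a certificate has degree at most a small multiple of $q^n$ or of $2^l$, where $\log n$ and $l$ are small. This gives the last assertion.

For NP-hardness, take an instance of 3-SAT in $k$ variables, with at least one clause and with three distinct variables in each clause. Let $\ell_1,\dots,\ell_k$ be the first $k$ primes not dividing $2[\F:\F_p]$. For each triple $\tau$ of variables occurring in a clause, let $M_\tau$ be the product of the three corresponding primes. Let $\pi_\tau\in\F_p[t]$ be irreducible of degree $M_\tau$. For fixed $p$, such a polynomial can be constructed deterministically in time polynomial in $M_\tau$ \cite{Sho90}. It remains irreducible over $\F$, and $t^{q^{2n}}\equiv t^{q^{2a}}\pmod{\pi_\tau}$ if and only if $n\equiv a\pmod{M_\tau}$.

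Let $I_\tau$ be the set of residues modulo $M_\tau$ whose three components lie in $\{0,1\}$ and, read as truth values, satisfy all the clauses on $\tau$. It has at most seven elements. Let $G_\tau(x)$ be the product $\prod_{a\in I_\tau}(x-t^{q^{2a}})$ with its coefficients reduced modulo $\pi_\tau$, and put
\[\Pi=t\prod_\tau\pi_\tau,\qquad G=\frac\Pi t\,x+\sum_\tau\frac\Pi{\pi_\tau}\,G_\tau.\]
These can be computed in polynomial time. For $x\in R$, we have $\Pi\mid G(x)$ if and only if $t\mid x$ and $\pi_\tau\mid G_\tau(x)$ for all $\tau$. This excludes $0$, $1$ and $1-t^{q^{2n}}$. By Lemma \ref{lem: orbit}, equation \eqref{eq: hard} is solvable if and only if some $n$ lies in $I_\tau$ modulo $M_\tau$ for all $\tau$. By the Chinese remainder theorem, this holds if and only if the instance is satisfiable.
\end{proof}

The doubly exponential bound in the theorem cannot be replaced by a singly exponential one, even in fixed positive genus.

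\begin{example}\label{ex: large}
For each prime $\ell\le B$ not dividing $2[\F:\F_p]$, let $\pi_\ell\in\F_p[t]$ be irreducible of degree $\ell$. Take $\Pi=t\prod\pi_\ell$ and $G=x^{q^2}-t$ in \eqref{eq: hard}. The curve is birational to $x^2-x=(t^2-t)y^r$, which has genus $\lfloor(r-1)/2\rfloor\ge1$. By the prime number theorem, the equation has total degree $d\asymp B^2/\log B$.

By Lemma \ref{lem: orbit}, for large $B$ its solutions are given by $x=t^{q^{2n}}$ with $n+1$ divisible by every such $\ell$. So the equation is solvable, and $\log n\gg B$ for every solution. Hence every solution satisfies
\[\deg x\ge\exp\exp\bigl(c\sqrt{d\log d}\bigr),\]
for a constant $c>0$ depending only on $q$.
\end{example}

\subsection{Rational points and varying constant fields}
We have not proved the analogous statements for solutions in $K$. Proposition \ref{prop: step} holds, with the same proof, when $D$ is empty. However, the construction in Proposition \ref{prop: coordinates} starts from a point of $D$, and curves of genus one would need a different argument. We have also kept $\F$ fixed. The proof of Lemma \ref{lem: RR} uses a small power of $p$, so it does not directly give bounds which are polynomial in $\log p$. Finally, Theorem \ref{thm: height} shows that the height bound hypothesis can fail over $R$ only for isotrivial curves, and only because of Frobenius. Example \ref{ex: large} therefore gives no evidence against the hypothesis over $\Z$.

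\end{document}
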